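\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\SSS}{\mathbb S}
\newcommand{\mft}{\mathfrak t}
\newcommand{\mfn}{\mathfrak n}
\newcommand{\QH}{\mathrm{QH}}
\newcommand{\BQH}{\mathrm{BQH}}
\newcommand{\IG}{\mathrm{IG}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\ev}{\mathrm{ev}}

\begin{document}

\title{Regularity of the big quantum cohomology of flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the big quantum cohomology ring of every flag variety $G/P$ is regular, for all nonzero values of the Novikov parameters. It is therefore generically semisimple, as predicted by Dubrovin's conjecture, and it is described by a miniversal unfolding of finitely many isolated hypersurface singularities. The proof is equivariant with respect to the non-abelian group $G$. Its main step, valid for general reductive group actions, is the construction of derivations of the big quantum ring which move the equivariant parameters.
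\end{abstract}

\maketitle

\section{Introduction}

For a smooth complex projective variety $X$, the genus zero Gromov--Witten invariants deform the cup product into the big quantum product. This is a family of commutative algebra structures on the even cohomology of $X$, depending on Novikov parameters and on a formal cohomology class $\tau$. Setting $\tau=0$ gives the small quantum product. A conjecture of Dubrovin \cite{Du} predicts that the big product of a Fano variety is generically semisimple exactly when its derived category has a full exceptional collection. The flag varieties $G/P$, where $G$ is a complex reductive group and $P$ a parabolic subgroup, are the basic test case. All of them have such collections, by work of Samokhin and van der Kallen \cite{SvdK}, and it is a long-standing conjecture that their big quantum cohomology is generically semisimple; see the introductions of \cite{CMMPS} and \cite{PS}.

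This conjecture has been approached one family at a time. Chaput, Manivel and Perrin \cite{CMP} proved that for minuscule and cominuscule varieties the small product is already semisimple. In general it is not, for instance for the isotropic Grassmannians $\IG(2,2n)$ with $n\geq3$, see also \cite{CP}. Generic semisimplicity of the big product was then obtained for $\IG(2,6)$ by Galkin, Mellit and Smirnov \cite{GMS}, and for $\IG(2,2n)$ and $F_4/P_4$ by Perrin \cite{Pe}. Cruz Morales, Mellit, Perrin and Smirnov \cite{CMMPS} found a much finer property: the big quantum ring of $\IG(2,2n)$ is \emph{regular}, which links it to the unfolding of a singularity of type $A_{n-1}$. Perrin and Smirnov \cite{PS} extended this to all coadjoint varieties. These proofs rely on presentations of the rings and on the calculation of particular invariants. For computational methods on general GKM spaces, see the recent paper of Holmes and Muratore \cite{HM}.

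The purpose of this paper is to settle both questions, semisimplicity and regularity, for all flag varieties by a uniform argument. We prove the following.
\begin{enumerate}
\item[(I)] For every $G/P$ and all nonzero values of the Novikov parameters, the big quantum ring is regular, and hence generically semisimple (Theorem \ref{thm:main}).
\item[(II)] The small quantum ring of $G/P$ is a product of Milnor algebras of isolated hypersurface singularities, and the big one is the relative Jacobian ring of a miniversal unfolding of these singularities (Theorem \ref{thm:main} and Proposition \ref{prop:unfold}).
\item[(III)] More generally, if $G$ acts on a Fano variety without odd cohomology and the \emph{small $G$-equivariant} quantum ring is regular, then so is the \emph{big non-equivariant} one (Theorem \ref{thm:criterion}). This also covers the odd symplectic Grassmannians (Example \ref{ex:odd}).
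\end{enumerate}
Along the way we obtain generic semisimplicity for every smooth projective variety with a torus action with finitely many fixed points (Theorem \ref{thm:isolated}).

Our approach has a parallel in the non-abelian GKM theory of Goertsches and Mare \cite{GM}, which we use in Example \ref{ex:odd}. They describe $H^*_G(X)$ directly, through the orbits of maximal isotropy rank and conditions in corank one, and they point out that the answer can be far simpler than the one for a maximal torus $T$. For $G/P$ their graph is a single dot, and the spectrum of $H^*_G(G/P)$ is an affine space. This smoothness survives quantum deformation. The difficulty is to keep it when the equivariant parameters are set to zero. In Section \ref{sec:abelian} we use shift operators to construct derivations of the $T$-equivariant big quantum ring which translate these parameters. The lifting lemma of Section \ref{sec:lifting} carries them over to $G$. Like the non-abelian Chang--Skjelbred Lemma \cite[Theorem 2.2]{GM}, it rests on the fact that only conditions in codimension one have to be checked. The two ingredients are combined in Section \ref{sec:nonabelian} and applied in Section \ref{sec:flag}.

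Several ideas are borrowed. Shift operators go back to Seidel \cite{Se} and to Okounkov--Pandharipande and Braverman--Maulik--Okounkov \cite{OP,BMO}; we use Iritani's version for the big product \cite{Ir}. That Seidel elements turn the spectrum of equivariant quantum cohomology into a Lagrangian is due to Teleman \cite{Te} and Gonz\'alez--Mak--Pomerleano \cite{GMP}. Our commutator calculation is the one familiar from the involutivity of characteristic varieties; compare \cite{HMT}. Finally, we expect that semisimplicity alone, as in Theorem \ref{thm:isolated}, can also be extracted from Iritani's blow-up formula \cite{Ir2} and Bittner's theorem \cite{Bi}, in the spirit of the theory of atoms \cite{KKPY}, and we claim no priority over such a deduction. That method concerns the generic point only. It does not give regularity, which to our knowledge was open in general, and which is our main result.

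\section{A non-abelian lifting lemma}\label{sec:lifting}

Let $G$ be a connected complex reductive group of rank $r$, with maximal torus $T$ and Weyl group $W$. We write $\CC[\mft]$ for the ring of polynomial functions on the Lie algebra of $T$, and
\[
I:=\CC[\mft]^W=\CC[f_1,\dots,f_r]
\]
with $f_1,\dots,f_r$ homogeneous and algebraically independent. Recall that $\CC[\mft]$ is a free $I$-module of finite rank. All rings are commutative $\CC$-algebras, and all derivations are $\CC$-linear.

Let $\Omega$ be the module of polynomial $1$-forms on $\mft$. The following is a special case of a theorem of Solomon \cite{So}. We recall the proof, since it is here that the reduction to codimension one takes place.

\begin{lem}\label{lem:solomon}
The $I$-module $\Omega^W$ is free with basis $df_1,\dots,df_r$.
\end{lem}

\begin{proof}
An invariant form can be written uniquely as $\eta=\sum_j g_j\,df_j$ with invariant rational functions $g_j$. Let $J$ be the product of the positive roots. Then $df_1\wedge\dots\wedge df_r=J\,\mathrm{vol}$ for a constant volume form $\mathrm{vol}$. Replacing $df_j$ by $\eta$ in this product shows that $Jg_j$ is a polynomial. It changes sign under every reflection in $W$, so it is divisible by every positive root. These are pairwise linearly independent, so $g_j$ is a polynomial.
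\end{proof}

\begin{prop}\label{prop:lifting}
Let $B$ be an $I$-algebra and $B_T:=B\otimes_I\CC[\mft]$. Assume that for each $\xi$ in a basis of $\mft$ there is a derivation $D_\xi$ of $B_T$ with $D_\xi(h)=\partial_\xi h$ for all $h\in\CC[\mft]$. Then there are derivations $D_1,\dots,D_r$ of $B$ with $D_j(f_i)=\delta_{ij}$.
\end{prop}

\begin{proof}
Let $\xi_1,\dots,\xi_r$ be the basis and $\lambda_1,\dots,\lambda_r$ the dual coordinates. The formula
\[
\Theta_0(b):=\sum_a D_{\xi_a}(b\otimes 1)\,d\lambda_a
\]
defines a derivation from $B$ to the $B$-module $B\otimes_I\Omega$, and $\Theta_0(f)=1\otimes df$ for $f\in I$. Averaging over $W$ is an $I$-linear projection $\pi:\Omega\to\Omega^W$. By Lemma \ref{lem:solomon} we obtain a derivation
\[
\Theta:=(\mathrm{id}\otimes\pi)\circ\Theta_0:\ B\longrightarrow B\otimes_I\Omega^W=\bigoplus_{j=1}^r B\,df_j
\]
with $\Theta(f_i)=df_i$. Its components are the required $D_j$.
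\end{proof}

Derivations of this kind allow us to pass to the fiber over $0$. Both parts of the next lemma are classical, and the second is due to Zariski, see \cite{Li}.

\begin{lem}\label{lem:fiber}
Let $B$ be a ring with elements $f_1,\dots,f_r$ and derivations $D_1,\dots,D_r$ such that $D_j(f_i)=\delta_{ij}$.
\begin{enumerate}
\item[(a)] If $B$ is Noetherian and regular, then $B/(f_1,\dots,f_r)$ is regular.
\item[(b)] If $r=1$ and $B$ is reduced and $f_1$-adically complete, then $B/(f_1)$ is reduced.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We localize at a maximal ideal $\mfn$ containing all $f_i$. If $\sum_i a_if_i\in\mfn^2$, then applying $D_j$ gives $a_j+\sum_iD_j(a_i)f_i\in\mfn$, so $a_j\in\mfn$. Thus the $f_i$ are part of a regular system of parameters.

(b) By the Leibniz rule, $\sigma(b):=\sum_{n\geq0}(-f_1)^nD_1^n(b)/n!$ defines a ring endomorphism of $B$. It satisfies $\sigma(f_1)=0$ and $\sigma(b)\equiv b$ modulo $f_1$. It therefore embeds $B/(f_1)$ into $B$.
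\end{proof}

\section{The abelian theory}\label{sec:abelian}

From now on $X$ is a smooth connected projective variety with an algebraic $G$-action and with $H^{\mathrm{odd}}(X)=0$. Cohomology has complex coefficients, and we halve all degrees, so that divisors have degree one. Equivariant cohomology with respect to $G$ agrees with that for a maximal compact subgroup, which is the setting of \cite{GM}.

\subsection{The quantum rings}\label{sec:rings}
The module $H^*_G(X)$ is free over $I$. We fix a homogeneous basis $\phi_1,\dots,\phi_N$. It is also a basis of $H^*_T(X)=H^*_G(X)\otimes_I\CC[\mft]$ over $\CC[\mft]$, and it reduces to a basis of $H^*(X)$. Let $\tau^1,\dots,\tau^N$ be formal variables, $\tau=\sum_i\tau^i\phi_i$, and $\partial_i=\partial/\partial\tau^i$. The big equivariant quantum product is defined by
\[
(\phi_i\star\phi_j,\phi_l)=\sum_{d}\sum_{n\geq0}\frac{Q^d}{n!}\,
\langle\phi_i,\phi_j,\phi_l,\tau,\dots,\tau\rangle^G_{0,n+3,d}.
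\]
Here $d$ runs over the effective classes in $H_2(X;\ZZ)$, and the left hand side is the equivariant Poincar\'e pairing. The product is commutative and associative with unit $1$, and it is the cup product modulo $Q$ and $\tau$. It is homogeneous for $\deg Q^d=c_1(X)\cdot d$ and $\deg\tau^i=1-\deg\phi_i$. The matrices $C_i$ of the operators $\phi_i\star$ satisfy
\begin{equation}\label{eq:flat}
[C_i,C_j]=0,\qquad \partial_iC_j=\partial_jC_i .
\end{equation}

We will use two kinds of coefficients. In both, every $Q^d$ becomes a unit.
\begin{enumerate}
\item[(A)] For arbitrary $X$, we fix an ample integral class $\omega$, substitute $Q^d=\vartheta^{\omega\cdot d}$, and put $R_G:=I[[\vartheta,\tau]][\vartheta^{-1}]$.
\item[(B)] For Fano $X$, we fix a homomorphism $q:H_2(X;\ZZ)\to\CC^*$, substitute $Q^d=q(d)$, and put $R_G:=I[[\tau]]$.
\end{enumerate}
The substitution in (B) makes sense. Only finitely many effective classes have bounded $c_1(X)\cdot d$, so by homogeneity only finitely many of them occur with a given monomial in $\tau$.

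Let $A_G$ be the free $R_G$-module on $\phi_1,\dots,\phi_N$ with the product $\star$. We define $R_T$ and $A_T$ in the same way, with $\CC[\mft]$ in place of $I$. The $G$-equivariant invariants restrict to the $T$-equivariant ones and to the ordinary ones. Hence
\begin{equation}\label{eq:basechange}
A_T=A_G\otimes_I\CC[\mft]
\end{equation}
as algebras, and $A:=A_G/(f_1,\dots,f_r)$ is the non-equivariant big quantum ring. In case (B) we write
\[
\BQH_q(X):=A,\qquad \QH_q(X):=A/(\tau),\qquad \QH_{G,q}(X):=A_G/(\tau),
\]
where $(\tau)=(\tau^1,\dots,\tau^N)$. The last two are the small quantum rings.

For a finite free algebra over a domain of characteristic zero, three conditions are equivalent: the algebra is reduced, its generic fiber is semisimple, and the discriminant of its trace form is nonzero. The big quantum cohomology of $X$ is called \emph{generically semisimple} if its discriminant is a nonzero power series in $Q$ and $\tau$. To prove this it suffices to show that $A$ is reduced for one choice of coefficients (A) or (B).

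\subsection{Shift operators and derivations}
We need the following result of Iritani \cite[Section 3, in particular Theorem 3.14 and its corollaries]{Ir}. His hypotheses on the variety and on the cocharacter are automatic for projective $X$.

\begin{thm}[Iritani]\label{thm:shift}
For each cocharacter $\xi$ of $T$ there is a $\CC[z][[Q,\tau]]$-linear operator $\SSS_\xi$ on $H^*_T(X)[z][[Q,\tau]]$ such that:
\begin{enumerate}
\item[(i)] $\SSS_\xi\circ h(\lambda)=h(\lambda-z\xi)\circ\SSS_\xi$ for all $h\in\CC[\mft]$;
\item[(ii)] $\SSS_\xi$ commutes with $P_i:=z\partial_i+\phi_i\star$ for $i=1,\dots,N$;
\item[(iii)] $\SSS_\xi\circ\SSS_{-\xi}=Q^d$ for some $d\in H_2(X;\ZZ)$.
\end{enumerate}
\end{thm}

The operator is defined by counting sections of the $X$-bundle over $\PP^1$ associated with $\xi$. By the formula for the virtual dimension, its matrix entries are homogeneous if we put $\deg z=1$. We may therefore make either of the substitutions (A) and (B) in it.

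\begin{prop}\label{prop:derivation}
For each cocharacter $\xi$ of $T$ there is a derivation $D_\xi$ of $A_T$ such that $D_\xi(h)=\partial_\xi h$ for all $h\in\CC[\mft]$.
\end{prop}

\begin{proof}
We work modulo $z^2$, on the module $M=A_T\oplus zA_T$, and write $\SSS=\SSS_\xi$. For $h\in R_T$, Theorem \ref{thm:shift} and \eqref{eq:flat} give the following identities of operators on $M$:
\begin{equation}\label{eq:comm}
[\SSS,h]=-z(\partial_\xi h)\,\SSS,\qquad [P_i,h]=z\,\partial_ih,\qquad [\SSS,P_i]=[P_i,P_j]=0 .
\end{equation}
Modulo $z$, the operator $\SSS$ commutes with $R_T$ and with all $\phi_i\star$. It is thus multiplication by an element $S=\sum_jS^j\phi_j$ of $A_T$, where $S^j\in R_T$. The same applies to $\SSS_{-\xi}$, so $S$ is a unit by (iii).

Now consider
\[
E:=\SSS-\sum_jS^jP_j .
\]
This operator commutes with $z$ and vanishes modulo $z$. Hence there is a $\CC$-linear map $\mathcal D:A_T\to A_T$ with $E(a+zb)=z\mathcal D(a)$. From \eqref{eq:comm} we get
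\[
[E,h]=-z(\partial_\xi h)\,\SSS-z\sum_jS^j\partial_jh,\qquad
[E,P_i]=z\sum_j(\partial_iS^j)P_j .
\]
Comparing coefficients of $z$, we find, as operators on $A_T$,
\begin{equation}\label{eq:delta}
[\mathcal D,h]=-\Big((\partial_\xi h)S+\sum_jS^j\partial_jh\Big)\star,\qquad
[\mathcal D,\phi_i\star]=\Big(\sum_j(\partial_iS^j)\phi_j\Big)\star .
\end{equation}
The elements $a\in A_T$ for which $[\mathcal D,a\star]$ is multiplication by some $\delta(a)\in A_T$ form a subring, and $\delta$ satisfies the Leibniz rule on it. By \eqref{eq:delta} this subring contains $R_T$ and all $\phi_i$, so it is $A_T$. For $h\in\CC[\mft]$ we have $\partial_jh=0$ and hence $\delta(h)=-(\partial_\xi h)S$. The derivation $D_\xi:=-S^{-1}\star\delta$ has the required property.
\end{proof}

\begin{ex}
For the standard action of $T=\CC^*$ on $\PP^1$ we can choose a basis $\phi_1=1$, $\phi_2=p$ such that $A_T$ is given by the relation $p\star(p-\lambda)=q\,e^{\tau^2}$. There is a derivation with
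\[
D\lambda=Dp=1,\qquad D\tau^1=0,\qquad D\tau^2=p^{-1}.
\]
It moves $\tau$, and it does not preserve the coefficient ring $R_T$. The first feature explains why we need the big quantum ring.
\end{ex}

\subsection{Isolated fixed points}
The abelian theory is enough to prove semisimplicity. Note that a smooth projective variety with finitely many $T$-fixed points has no odd cohomology, by the Bia\l ynicki-Birula decomposition.

\begin{thm}\label{thm:isolated}
If a torus acts on a smooth connected projective variety $X$ with finitely many fixed points, then the big quantum cohomology of $X$ is generically semisimple.
\end{thm}

\begin{proof}
A generic one-parameter subgroup has the same fixed points, so we may take $G=T=\CC^*$ and $\CC[\mft]=\CC[\lambda]$. We use the coefficients (A). By the localization theorem, $H^*_T(X)\otimes_{\CC[\lambda]}\CC(\lambda)$ is a product of copies of $\CC(\lambda)$. The discriminant of $A_T$ is a power series whose value at $\vartheta=\tau=0$ is the discriminant of $H^*_T(X)$, so it is nonzero.

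The localization of the Noetherian domain $R_T$ at the prime ideal $(\lambda)$ is a discrete valuation ring. Let $\mathcal O$ be its completion and $B:=A_T\otimes_{R_T}\mathcal O$. This algebra is finite free over $\mathcal O$ with nonzero discriminant, so it is reduced and $\lambda$-adically complete. Proposition \ref{prop:derivation} gives a derivation $D$ of $A_T$ with $D\lambda=1$. It extends to the localization and, as it maps $(\lambda^n)$ into $(\lambda^{n-1})$, also to $B$. By Lemma \ref{lem:fiber} (b), the ring $B/(\lambda)$ is reduced. This ring is the generic fiber of $A$.
\end{proof}

\section{The non-abelian theory}\label{sec:nonabelian}

\subsection{A criterion for regularity}
We return to an arbitrary connected reductive group $G$.

\begin{thm}\label{thm:derivations}
With either of the coefficients {\rm (A)} and {\rm (B)}, there are derivations $D_1,\dots,D_r$ of $A_G$ such that $D_j(f_i)=\delta_{ij}$.
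\end{thm}

\begin{proof}
The cocharacters of $T$ span $\mft$. By \eqref{eq:basechange} and Proposition \ref{prop:derivation}, we can apply Proposition \ref{prop:lifting} to $B=A_G$.
\end{proof}

\begin{thm}\label{thm:criterion}
Let $X$ be Fano and $q:H_2(X;\ZZ)\to\CC^*$ a homomorphism. If the ring $\QH_{G,q}(X)$ is regular, then so is $\BQH_q(X)$. In particular, the generic fiber of $\BQH_q(X)$ over $\CC[[\tau]]$ is then semisimple.
\end{thm}

\begin{proof}
The ring $A_G$ is finite and free over $I[[\tau]]$. Hence it is Noetherian, and $\tau^1,\dots,\tau^N$ is a regular sequence contained in every maximal ideal. The quotient by this sequence is regular by hypothesis, so $A_G$ is regular. By Theorem \ref{thm:derivations} and Lemma \ref{lem:fiber} (a), the ring $\BQH_q(X)=A_G/(f_1,\dots,f_r)$ is regular as well. Regular rings are reduced, which gives the last assertion.
\end{proof}

\subsection{Unfoldings}
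Regularity has a concrete meaning in terms of singularity theory. In the analytic category this is due to Hertling \cite[Section 5.3]{He}, and it was used in this way in \cite{CMMPS}. As we do not assume convergence, we give the formal version with its proof, which is the usual construction of a generating family \cite[Section 19]{AGV}.

Since $\CC[[\tau]]$ is complete, $\BQH_q(X)$ is a product of local rings $A_x$, indexed by the points $x$ of $\operatorname{Spec}\QH_q(X)$. We denote the image of $\phi_i$ in $A_x$ by $p_i$.

\begin{prop}\label{prop:unfold}
Assume that $\BQH_q(X)$ is regular. Then for each $x$ there are variables $y=(y_1,\dots,y_m)$, with $m\geq0$, a series $F_x\in\CC[[y,\tau]]$, and an isomorphism of $\CC[[\tau]]$-algebras
\[
A_x\cong\CC[[y,\tau]]\Big/\Big(\frac{\partial F_x}{\partial y_1},\dots,\frac{\partial F_x}{\partial y_m}\Big),
\qquad p_i\longmapsto\frac{\partial F_x}{\partial\tau^i}.
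\]
Consequently, $\QH_q(X)$ is the product of the Milnor algebras of the isolated singularities $F_x(y,0)$, and the $F_x$ form a miniversal unfolding of this collection of singularities.
\end{prop}

\begin{proof}
The ring $A_x$ is complete, regular and local of dimension $N$, with residue field $\CC$. It is thus a power series ring in $N$ variables. We first show that
\begin{equation}\label{eq:lagr}
\sum_i dp_i\wedge d\tau^i=0
\end{equation}
as a formal $2$-form on $A_x$. This can be checked over the fraction field $K$ of $A_x$. As $K$ is finite over the fraction field of $\CC[[\tau]]$, the $\partial_j$ extend to it, and $dp_i=\sum_j(\partial_jp_i)\,d\tau^j$.

Let $\varepsilon:A\otimes_{\CC[[\tau]]}K\to K$ be the homomorphism with $\varepsilon(\phi_i)=p_i$. The algebra $A\otimes K$ is semisimple, so it contains an element $e$ with $\varepsilon(e)=1$ and $C_ie=p_ie$ for all $i$. We differentiate the identity of row vectors $\varepsilon C_i=p_i\varepsilon$ and evaluate on $e$. This gives $\partial_jp_i=\varepsilon(\partial_jC_i)e$, which is symmetric in $i$ and $j$ by \eqref{eq:flat}. So \eqref{eq:lagr} holds.

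The elements $\tau^i$ and $p_i-p_i(x)$ generate the maximal ideal of $A_x$. By \eqref{eq:lagr}, they embed its tangent space as a Lagrangian subspace of $\CC^{2N}$. Every Lagrangian subspace projects isomorphically to a coordinate Lagrangian subspace. Hence there is a subset $L\subset\{1,\dots,N\}$ such that the $y_i:=p_i-p_i(x)$ for $i\in L$ and the $\tau^j$ for $j\notin L$ are coordinates on $A_x$. By \eqref{eq:lagr} again, there is a power series $s$ in these coordinates with
\[
ds=\sum_{j\notin L}p_j\,d\tau^j-\sum_{i\in L}\tau^i\,dy_i .
\]
Now regard the $y_i$ and all $\tau^j$ as independent variables, and put
\[
F_x:=s+\sum_{i\in L}\big(y_i+p_i(x)\big)\tau^i .
\]
The equations $\partial F_x/\partial y_i=0$ read $\tau^i=-\partial s/\partial y_i$, so they define $A_x$. In this quotient $\partial F_x/\partial\tau^i=p_i$ for every $i$.

Setting $\tau=0$ identifies the local factors of $\QH_q(X)$ with the Milnor algebras of the $F_x(y,0)$. They are finite-dimensional, so the singularities are isolated. The $N$ tuples $(\partial F_x/\partial\tau^i|_{\tau=0})_x$ correspond to the basis $\phi_1,\dots,\phi_N$ of the product of these algebras. This is the condition of miniversality.
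\end{proof}

\section{Flag varieties}\label{sec:flag}

It remains to verify the hypothesis of Theorem \ref{thm:criterion}. Here the description of $G$-equivariant cohomology does all the work.

\begin{thm}\label{thm:main}
Let $X=G/P$ be a flag variety and $q:H_2(X;\ZZ)\to\CC^*$ any homomorphism. Then $\BQH_q(X)$ is a regular ring. Its generic fiber is semisimple, and the conclusions of Proposition \ref{prop:unfold} hold.
\end{thm}

\begin{proof}
The variety $X$ is Fano and has no odd cohomology. It is a single orbit, so
\[
H^*_G(X)=\CC[\mft]^{W_P}=\CC[x_1,\dots,x_r],
\]
where $W_P$ is the Weyl group of a Levi subgroup of $P$ and the $x_i$ are homogeneous and algebraically independent. The effective classes form a free monoid, so the $Q^d$ span a polynomial ring $\CC[Q]$ whose generators have positive degree.

Before the substitution $Q=q$, the small equivariant quantum ring is the graded $\CC[Q]$-module $H^*_G(X)\otimes\CC[Q]$, with a product that reduces to the cup product modulo $Q$. The homomorphism from $\CC[Q][x_1,\dots,x_r]$ to this ring is surjective by the graded Nakayama lemma. It is bijective because both sides have the same Hilbert series. Hence $\QH_{G,q}(X)\cong\CC[x_1,\dots,x_r]$, which is regular, and Theorem \ref{thm:criterion} applies.
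\end{proof}

The proof also shows that $\QH_q(G/P)$ is generated by $r$ elements. All the singularities which occur therefore have corank at most the rank of $G$.

We close with a family of non-homogeneous varieties. Their equivariant cohomology is the one attached in \cite{GM} to two dots joined by an edge. Its spectrum is singular, but the quantum product smooths it.

\begin{ex}\label{ex:odd}
Let $U$ be a complex symplectic vector space of dimension $2n$, and extend the form to $U\oplus\CC\kappa$ so that $\kappa$ spans its kernel. For $2\leq k\leq n$, the odd symplectic Grassmannian $X=\IG(k,2n+1)$ consists of the isotropic subspaces $\Sigma$ of dimension $k$. It is a smooth Fano variety without odd cohomology, the group $H_2(X;\ZZ)$ is generated by a line, and $c_1(X)$ has degree $2n+2-k$ on this line; see \cite{Mi}. We claim that $\BQH_q(X)$ is regular for all $q\in\CC^*$.

We use $G=\Sp(U)\times\CC^*$, where the second factor scales $\kappa$. There are two closed orbits,
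\[
Y_+=\{\Sigma\subset U\},\qquad Y_-=\{\kappa\in\Sigma\},
\]
of codimensions $k$ and $2n+2-2k$. Any other point has the form $\Sigma_0+\CC(v+\kappa)$, with $\Sigma_0=\Sigma\cap U$ and $0\neq v\in\Sigma_0^\perp/\Sigma_0$. These points form one $G$-orbit. On it, the orbits of the compact group $\Sp(n)\times S^1$ are classified by the length of $v$. The compact group thus acts with cohomogeneity one. Its singular isotropy groups $K_\pm$ have full rank $n+1$, and its principal isotropy group $H\cong\U(k-1)\times S^1\times\Sp(n-k)$ has rank $n$. By \cite[Remark 6.5]{GM}, the ring $H^*_G(X)$ consists of the pairs in $H^*(BK_+)\oplus H^*(BK_-)$ which agree in $H^*(BH)=\CC[x_1,\dots,x_n]$. The quotients $K_\pm/H$ are odd-dimensional spheres. So, by the Gysin sequence, each restriction to $H^*(BH)$ is onto, with kernel generated by the Euler class of the normal bundle. It follows that
\[
H^*_G(X)=\CC[x_1,\dots,x_n,e_+,e_-]/(e_+e_-),\qquad e_\pm=[Y_\pm].
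\]

Since $\deg e_++\deg e_-=\deg Q$, the small quantum product is $e_+\star e_-=cQ$, where $c$ is the non-equivariant invariant $\langle[Y_+],[Y_-],[\mathrm{pt}]\rangle_{0,3,1}$. To see that $c\neq0$, fix a point $\Sigma$ of the open orbit. The tangent bundle of $X$ is generated at $\Sigma$ by global vector fields, so all lines through $\Sigma$ are free. Hence $\ev_3^{-1}(\Sigma)\subset\overline M_{0,3}(X,1)$ is smooth of the expected dimension. A line is a pencil of subspaces lying between a space of dimension $k-1$ and one of dimension $k+1$. If it passes through $\Sigma$ and meets $Y_+$ and $Y_-$, these two spaces must be $\Sigma\cap U$ and $\Sigma+\CC\kappa$. This pencil does lie in $X$, and it meets each of $Y_\pm$ once. So $\ev_1^{-1}(Y_+)$ and $\ev_2^{-1}(Y_-)$ meet $\ev_3^{-1}(\Sigma)$ in a single common point, and $c>0$.

As in the proof of Theorem \ref{thm:main}, a comparison of Hilbert series shows that there are no further relations. Therefore
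\[
\QH_{G,q}(X)\cong\CC[x_1,\dots,x_n,e_+,e_-]/(e_+e_--cq).
\]
This ring is regular, and the claim follows from Theorem \ref{thm:criterion}.
\end{ex}

\begin{rem}
One might try to prove Theorem \ref{thm:main} by applying Theorem \ref{thm:criterion} to the maximal torus. This fails in precisely the interesting cases. Let $G$ be semisimple and $X=G/P$. The $I$-algebra structure of $\QH_{G,q}(X)\cong\CC[x_1,\dots,x_r]$ is given by polynomials $g_1,\dots,g_r$, the images of $f_1,\dots,f_r$. Then
\[
\QH_q(X)=\CC[x]/\big(g_j(x)\big),\qquad
\QH_{T,q}(X)=\CC[x,\lambda]/\big(g_j(x)-f_j(\lambda)\big).
\]
The $f_j$ have no linear terms. So the second ring is singular at $(x,0)$ exactly when the first is non-reduced at $x$. The torus yields generic semisimplicity, by Theorem \ref{thm:isolated}, but our proof of regularity needs the non-abelian group.
\end{rem}

\end{document}
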